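\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\cC}{\mathcal C}
\newcommand{\hW}{\widehat W}
\newcommand{\tr}{\operatorname{tr}}
\numberwithin{equation}{section}

\begin{document}
\title[Non-commutative mutations and positivity]{Non-commutative mutations in arbitrary rank and their positive Laurent property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the non-commutative positive Laurent property for the cluster transformations attached to a system of curves on a surface, along any sequence of mutations that creates no $2$-cycles. We show that for an acyclic quiver every sequence is of this kind, answering a question of Shende, Treumann and Williams. This extends the non-commutative $A_1$ $T$-system and Kontsevich's rank $2$ recursions to all acyclic quivers and to all mutations. The Laurent expansion is obtained as a partition function of holomorphic half-cylinders in a symplectic $4$-manifold.
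\end{abstract}

\maketitle
\tableofcontents

\section{Cluster mutations and their non-commutative versions}

A seed of a cluster algebra \cite{FZ1} consists of a skew-symmetric matrix $(b_{ij})$, or quiver, and of commuting variables $x_i$. The mutation at $k$ changes the quiver and replaces $x_k$ by $x_k'$, where
$$x_k'\,x_k=\prod_{b_{ik}>0}x_i^{b_{ik}}+\prod_{b_{ik}<0}x_i^{-b_{ik}}.$$
The variables of any seed are Laurent polynomials in those of any other seed, and the coefficients are non-negative \cite{LS2,GHKK}.

For fully non-commutative (NC) variables, this positive Laurent property is known mainly in two families. The first is Kontsevich's rank $2$ recursion \cite{Ko}, treated in \cite{DFK,BR1,LS1,Ru}. The second comes from triangulated surfaces and orbifolds \cite{BR2,BHR}. An early example of the second kind is Di Francesco's NC $A_1$ $T$-system \cite{DF},
\begin{equation}\label{tsys}
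T_{j,k+1}\,T^\bullet_{j,k-1}=1+T_{j-1,k}\,T^\bullet_{j+1,k},
\end{equation}
which uses only the mutations at sinks and sources of a quiver of type $A$. Di Francesco asked for an extension to a full NC cluster algebra, with more mutations, and for versions of higher rank.

A general notion of NC mutation was found by Shende, Treumann and Williams \cite{STW}. It acts on local systems on a surface carrying a system of curves, whose crossings are the arrows of the quiver. Goncharov and Kontsevich \cite{GK} study transformations of the same type for bipartite ribbon graphs. Mutations can be iterated as long as no two curves cross with both signs. Casals and Gao \cite{CG} showed that this never happens for the curves attached to a positive braid, and it was asked in \cite{STW} whether the same holds for acyclic quivers.

In this paper we prove the NC positive Laurent property for all such sequences of mutations, and we answer the question on acyclic quivers. As a result, the initial NC variables of any acyclic quiver are positive Laurent polynomials in every seed. The proof does not use commutative positivity.

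Section 2 contains the definitions and the results. In Section 3 we recover the commutative theory, the system \eqref{tsys} and the rank $2$ recursion.

In Section 4 we attach a partition function to a Lagrangian surface in a symplectic $4$-manifold. It counts holomorphic half-cylinders according to the homotopy class of their boundary, and we show that it has non-negative coefficients. Such half-cylinders were introduced by Cieliebak and Latschev \cite{CL}. The sign we give them, and the idea of controlling it by stretching the neck, are due to Welschinger in real enumerative geometry \cite{W1,W2}; see also \cite[\S5.2]{MSi} for signs forced by automatic transversality.

In Section 5 we show that Lagrangian disc surgery acts on the partition function by NC mutation. The surgery and its effect on curves come from \cite{Y,STW}. The fact that a corner of a holomorphic curve has one smoothing on one side of the surgery and two on the other is due to Fukaya, Oh, Ohta and Ono \cite{FOOO}, and is closely related to the wall-crossing formulas of \cite{PT,DET}. We prove both in the form we need, as we must follow homotopy classes and double points of boundaries.

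Section 6 deals with acyclic quivers, and Section 7 lists what remains open.

\section{Non-commutative mutations}

\subsection{Definition}

Let $\Sigma$ be a compact connected oriented surface with boundary, and $M\subset\partial\Sigma$ a non-empty finite set. Let $\Pi$ be the groupoid of homotopy classes of paths with ends in $M$, composed from left to right. It is freely generated by the edges of a graph $\Gamma\subset\Sigma$ with vertex set $M$. A local system of rank $N$ is a homomorphism $\rho:\Pi\to GL_N(\C)$. It amounts to one invertible matrix for each edge of $\Gamma$, and each holonomy $\rho(\beta)$ is a NC Laurent monomial in these matrices.

A \emph{configuration} $\cC=(C_1,\dots,C_n)$ is a list of non-contractible oriented simple closed curves in $\Sigma$, each taken up to isotopy. A path crosses $C_i$ \emph{positively} if it goes from the left of $C_i$ to its right, and $\beta\cdot C_i$ denotes the signed number of crossings. The quiver of $\cC$ is given by $b_{ij}=C_j\cdot C_i$.

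We call $\cC$ \emph{coherent} if any two of its curves can be isotoped so that all their crossings have the same sign. Putting the curves in minimal position achieves this for all pairs at once. Such a position, without triple points, is called \emph{tight}.

\begin{defn}[\cite{STW}]
The mutation $\mu_k(\cC,\rho)=(\cC',\rho')$ is defined as follows. The curve $C_k'$ is $C_k$ reversed. If $C_i\cdot C_k>0$, then $C_i'$ is the Dehn twist of $C_i$ obtained by inserting the loop $C_k$ at each crossing. The other curves are unchanged. The local systems are related by
\begin{equation}\label{mut}
\rho(\beta)=\big(1+\rho'(c_1)\big)^{e_1}\cdots\big(1+\rho'(c_r)\big)^{e_r}\,\rho'(\beta).
\end{equation}
Here $e_1,\dots,e_r$ are the signs of the successive crossings of $\beta$ with $C_k$, and $c_j$ is the loop that follows $\beta$ to the $j$-th crossing, goes once around $C_k$, and returns.
\end{defn}

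In other words, $\rho$ is obtained by cutting $\rho'$ along $C_k$ and regluing it by one plus its monodromy. This leaves the monodromy unchanged, so \eqref{mut} is birational. Mutating twice at $k$ applies a Dehn twist to the whole pair $(\cC,\rho)$.

A sequence of mutations $(\cC_0,\rho_0)\to\cdots\to(\cC_m,\rho_m)$ is \emph{admissible} if $\cC_0,\dots,\cC_{m-1}$ are coherent.

\subsection{Cluster variables}

\begin{defn}
A \emph{positive arc} for $\cC$ is an embedded arc $\gamma$ joining two distinct points of $M$ which, in minimal position, crosses the curves $C_i$ only positively. It is \emph{dual} to $C_k$ if $\gamma\cdot C_i=\delta_{ik}$ for all $i$. The holonomies of dual arcs are the \emph{NC cluster variables} of $(\cC,\rho)$.
\end{defn}

\begin{example}\label{plumb}\rm
Let $Q$ be a connected quiver without loops or $2$-cycles. Take a circle for each vertex. For each arrow, make the two circles cross once, with the sign given by the arrow, in any order along the circles. Thickening this graph gives a coherent configuration with quiver $Q$, called a \emph{plumbing}.

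Each edge $e$ of the graph is crossed by a dual arc, with variable $x_e$. If $M$ is the set of ends of these arcs, they generate $\Pi$ together with the boundary segments, which play the role of frozen variables. For $e\subset C_k$, the reversed arc has holonomy $x_e'$ in $\rho'$, where
\begin{equation}\label{exch}
x_e'\,x_e=1+Y_e .
\end{equation}
Here $Y_e$ is the ordered product of the variables, inverse variables and frozen variables met on going once around $C_k$ on its right side, starting from $e$.
\end{example}

\subsection{Main results}

\begin{thm}[NC positive Laurent property]\label{main}
Let $(\cC_0,\rho_0)\to\cdots\to(\cC_m,\rho_m)$ be an admissible sequence of mutations, and let $\gamma$ be a positive arc for $\cC_0$. Then
$$\rho_0(\gamma)=\sum_\beta n_\beta\,\rho_m(\beta),$$
where $\beta$ runs over finitely many paths with the same ends as $\gamma$, and the $n_\beta$ are positive integers. The paths and the integers do not depend on the local system or on its rank.
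\end{thm}

As the identity holds for generic matrices of every size, it holds in the free skew field \cite{Am}.

\begin{thm}\label{acyc}
If $\cC_0$ is coherent and its quiver is acyclic, then every sequence of mutations starting from $\cC_0$ is admissible.
\end{thm}

\begin{cor}\label{cor}
Consider a plumbing of an acyclic quiver $Q$.
\begin{enumerate}
\item The variables $x_e$ are NC Laurent polynomials with non-negative integer coefficients in every seed.
\item If $Q$ has type $A_n$, $D_n$, $E_6$, $E_7$ or $E_8$, then every cluster variable has NC lifts, and these are positive NC Laurent polynomials in every seed.
\item If a sequence of mutations returns the commutative cluster with principal coefficients to itself, up to a permutation, then its NC version is a monomial substitution.
\end{enumerate}
\end{cor}

By \cite[Theorem 1.1]{CG}, every sequence is also admissible for the configuration of a positive braid. Theorem \ref{main} therefore applies to all mutations of the quivers $A_r\,\square\,A_s$ of the higher rank $T$-systems, which arise from torus braids.

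\section{Reductions to known systems}

\subsection{The commutative case}

For $N=1$, the numbers $y_i=\rho(C_i)$ transform by $y_k'=y_k^{-1}$ and $y_i'=y_i\,y_k^{\max(b_{ki},0)}(1+y_k)^{-b_{ki}}$. This is the usual mutation of $Y$-seeds. Treat $\gamma$ as one more vertex, which is never mutated. The separation formula \cite[Proposition 3.13]{FZ4} shows that $\rho_0(\gamma)$ is a monomial times $\prod_iF_i^{\,\gamma\cdot C_i}$, where $F_i$ is the $F$-polynomial of the $i$-th variable of the first seed with respect to the last one. So dual arcs lift cluster variables, up to a monomial factor, and
\begin{equation}\label{count}
\sum_\beta n_\beta=\prod_iF_i(1,\dots,1)^{\gamma\cdot C_i}.
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor}]
Part (1) combines the two theorems. For (2), every cluster variable belongs to a seed reached by mutations at sinks and sources \cite{FZ2}. Up to a Dehn twist of $\Sigma$, such a mutation only reverses a curve. That seed is therefore again an acyclic plumbing, and (1) applies to it. In (3) all $F_i$ equal $1$, so by \eqref{count} each generator of $\Pi$ is sent to a single path.
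\end{proof}

\subsection{The NC $A_1$ $T$-system}

Let $(m_j)$ be an initial data path as in \cite{DF}, so $|m_{j+1}-m_j|=1$. Take the plumbing of a long chain of curves with $C_j\cdot C_{j+1}=m_{j+1}-m_j$. Let $t_j$ be the variable of the edge of $C_j$ that runs from $C_{j-1}$ to $C_{j+1}$, and $t_j^\bullet$ that of the other edge. Set the frozen variables to $1$. The two ways of going around the crossing of $C_j$ and $C_{j+1}$ give
$$t_j\,t_{j+1}^\bullet=t_{j+1}\,t_j^\bullet\quad\text{if }m_{j+1}>m_j,\qquad
t_j^\bullet\,t_{j+1}=t_{j+1}^\bullet\,t_j\quad\text{if }m_{j+1}<m_j .$$
These are the relations imposed on the initial data in \cite{DF}. At a local minimum of the path, $\mu_j$ only reverses $C_j$, and \eqref{exch} reads $t_j'\,t_j^\bullet=1+t_{j-1}t_{j+1}^\bullet$. This is \eqref{tsys}.

Between two up steps, \eqref{exch} reads $x'\,t_j^\bullet=1+(t_{j-1}^\bullet)^{-1}t_{j+1}^\bullet$. With $b'=t^\bullet_{j-1}x'$ this becomes $b'\,t_j^\bullet=t_{j-1}^\bullet+t_{j+1}^\bullet$, the additional mutation proposed at the end of \cite{DF}.

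\subsection{Rank $2$}

Let $x,y$ generate the fundamental group of a one-holed torus, and let $\Sigma$ be its cover with group $\Z/r\times\Z/r'$. The lifts of the two generating curves form a plumbing of the complete bipartite quiver, with monodromies $x^{\pm r}$ and $y^{\pm r'}$. On local systems pulled back from the torus, mutating at all curves of one family exchanges $y$ for $(1+x^r)y^{-1}$, and similarly for the other family. Up to monomial changes of generators, these are Kontsevich's maps.

\section{Solution via holomorphic half-cylinders}

We use the standard Fredholm theory, transversality and monotonicity for holomorphic curves \cite{MS,Wen}, and the compactness theorem of symplectic field theory (SFT) \cite{BEHWZ,Ab}.

\subsection{Double points of loops}

Let $L$ be a closed hyperbolic surface, possibly non-orientable. For an immersed loop $\beta$, let $[\beta]$ be its free homotopy class and $d(\beta)\in\Z/2$ the number of double points of a generic perturbation. Then $d$ is invariant under regular homotopy and changes when a kink is added. For a primitive class, let $d_0[\beta]$ be the value of $d$ on its geodesic.

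Let $C$ be an oriented two-sided simple geodesic, crossed transversally $r$ times by $\beta$. For a set $I$ of crossings, let $\beta_I$ be the immersed loop that makes one extra turn along $C$ at each crossing in $I$, while moving monotonically across a thin annulus around $C$.

\begin{lemma}\label{parity}
We have $d(\beta_I)=d(\beta)+(r-1)|I|$. If $\beta$ is a geodesic and $[\beta_I]$ is primitive, then $d(\beta_I)=d_0[\beta_I]$.
\end{lemma}
\begin{proof}
An extra turn of one strand changes the parity of its crossings with each of the other $r-1$ strands. This gives the first claim.

If $\beta$ is a geodesic, a lift of $\beta_I$ to the universal cover crosses each lift of $C$ at most once and is embedded in between. So it is embedded, and all double points of $\beta_I$ come from pairs of distinct lifts. Two distinct lifts have four distinct ends at infinity, and they cross an odd number of times exactly when these ends are linked. The same holds for the geodesic in $[\beta_I]$.
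\end{proof}

The last argument also shows that $d_0$ does not depend on the metric.

\subsection{The partition function}

Let $(W,\omega=d\lambda)$ be a $4$-dimensional Liouville domain, and $\hW=W\cup([0,\infty)\times\partial W)$ its completion. We assume given a closed Reeb orbit $g$ in $\partial W$ and a class $\eta\in H^1(W;\Z)$ such that:
\begin{itemize}
\item[(H)] $g$ is nondegenerate with odd Conley--Zehnder index, every other closed orbit has a larger period, and $\eta(g)=-1$.
\end{itemize}
All almost complex structures $J$ are compatible with $\omega$ and equal to a fixed cylindrical one on the end.

Let $L\subset\operatorname{int}W$ be a closed connected exact Lagrangian surface with $\chi(L)<0$. A \emph{half-cylinder} is a $J$-holomorphic map
$$u:\A=[0,\infty)\times S^1\to\hW$$
with boundary on $L$ and positively asymptotic to a fixed parametrization of $g$. We write $(\tau,t)$ for the coordinates on $\A$, and $\partial u$ for the boundary loop with the boundary orientation. Then $\eta(\partial u)=1$, so $[\partial u]$ is primitive.

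The linearized operator $D_u$ acts on exponentially decaying sections of $u^*T\hW$ with boundary values in $TL$, together with one more direction which translates the end. Let $\mathcal M(L,J)$ be the set of half-cylinders for which $D_u$ has index $0$. We call $J$ \emph{regular} if all these operators are invertible.

\begin{lemma}\label{basic}
\begin{enumerate}
\item $\mathcal M(L,J)$ is compact, and so is its union over a compact family of $J$.
\item A structure $J$, or a path of structures, can be made regular by a small perturbation in a collar of $\partial W$.
\item For $u\in\mathcal M(L,J)$, the operator $D_u$ is invertible if and only if $u$ is an immersion.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Consider an SFT limit. Its orbits have period at most that of $g$, so they all equal $g$. It contains no plane, since $\eta(g)\neq0$, and no non-constant sphere or disc, by exactness. The boundary cannot shrink to a point, since $\eta(\partial u)=1$. So the limit is a single half-cylinder.

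(2) The orbit $g$ is simple, so points near infinity are injective points of $u$. Injective points are then dense in the unbounded component of $u^{-1}(\hW\setminus L)$, and this component passes through the collar. The usual Sard--Smale argument applies.

(3) This is a case of \cite[Theorem 1]{Wen}. We recall the argument, which will be used again. If $du$ vanishes at a point, take a meromorphic vector field $X$ on $\A$ with a simple pole there, tangent to the boundary and asymptotic to a real multiple of $\partial_\tau$. Then $du(X)$ is a non-zero element of $\ker D_u$.

If $u$ is immersed, $D_u$ is triangular with respect to a splitting into tangent and normal bundles. The tangent entry is the standard operator $\bar\partial$, which is invertible. The normal entry is an operator of index $0$ on a line bundle. A non-zero element of its kernel would have at most $c_N$ zeros, boundary zeros counting one half, where
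$$2c_N=\text{index}-2+\#\{\text{even punctures}\}+\#\{\text{boundary components}\}=-1.$$
So the normal entry is invertible, whatever its term of order zero.
\end{proof}

\begin{defn}
For regular $J$, the \emph{partition function} of $L$ is the finite sum
\begin{equation}\label{Z}
Z(L)=\sum_{u\in\mathcal M(L,J)}(-1)^{d(\partial u)+d_0[\partial u]}\,[\partial u].
\end{equation}
\end{defn}

\begin{prop}\label{inv}
$Z(L)$ does not depend on $J$, and is invariant under isotopies of $L$ through exact Lagrangians.
\end{prop}
\begin{proof}
Such an isotopy is induced by a Hamiltonian isotopy supported in $\operatorname{int}W$, so it suffices to vary $J$. Over a generic path of structures, the moduli spaces form a compact $1$-manifold. Let $(u_r)_{0\le r\le1}$ be one of its arcs. The mod $2$ spectral flow $f$ of the operators $D_{u_r}$ is $0$ if the ends of the arc lie over different ends of the path, and $1$ otherwise. It is therefore enough to show that
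\begin{equation}\label{sf}
f=d(\partial u_0)+d(\partial u_1).
\end{equation}

Trivialize the bundles $u_r^*T\hW$ continuously in $r$, in a fixed way at infinity. For $r=0,1$ we may take the frame to consist of $\partial_\tau u_r$ and a normal vector, in such a way that the boundary condition is $i\R\oplus\ell(t)$ for a loop $\ell$ of real lines in $\C$.

Consider all triangular operators of index $0$ with the given asymptotics, with standard first diagonal entry, and with a boundary condition of this form. They form a connected set, and they are invertible by the proof of Lemma \ref{basic}(3). Close up the path $D_{u_r}$ inside this set. We get a loop of operators whose determinant line bundle has $w_1=f$.

The boundary conditions of this loop form a totally real plane bundle $F$ over the torus $S^1_r\times S^1_t$. By rotating $\ell$ along the closing path, we arrange that $F$ has Maslov index zero in the $r$ direction. For such a loop of operators on a disc, $w_1$ of the determinant bundle equals $\langle w_2(F),[S^1\times S^1]\rangle$ \cite[Lemma 11.7]{Se}. This applies here after gluing a fixed operator at the puncture.

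Finally, $w_2(F)$ counts the zeros of a generic section mod $2$. Take the section $\partial_tu_r$ over the arc and the constant section $(i,0)$ over the closing path. After a generic perturbation of the homotopy $\partial u_r$, its zeros are the moments at which a kink appears or disappears. This proves \eqref{sf}.
\end{proof}

\subsection{Positivity}

On $T^*L$ we use $\lambda=-p\,dq$, so that $\omega=dq\wedge dp$.

\begin{thm}\label{pos}
All coefficients of $Z(L)$ are non-negative.
\end{thm}
\begin{proof}
Identify a neighbourhood of $L$ with a disc bundle in $T^*L$ for a hyperbolic metric. As $L$ is exact, we may assume that the two Liouville forms agree there. Stretch the neck along the boundary of this neighbourhood. On the limit $T^*L$, take the structure that sends the horizontal lift of a vector to $\varrho(|p|)$ times its vertical lift, where $\varrho=1$ near $0$ and $\varrho(|p|)=|p|$ for large $|p|$. Let $J_n$ be regular structures along this degeneration. We claim that all signs in \eqref{Z} are positive for large $n$.

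Otherwise, take an SFT limit of half-cylinders $u_n$ of negative sign. By exactness, every non-constant component of the limit has a positive puncture. Going upwards from any positive puncture therefore leads to $g$. As the genus is zero, the component $u$ that carries the boundary has exactly one puncture. It is a half-cylinder in $T^*L$, asymptotic to the orbit over the geodesic in the class $[\partial u]$. Let $l$ be the length of this geodesic.

We now use the length estimate of \cite{CL}. Put $\alpha=\lambda/|p|$. The form $d\alpha$ is non-negative on complex lines, and vanishes only on the line spanned by the radial and geodesic directions. On a regular level curve of $|p|\circ u$, oriented as the boundary of the sublevel set, $u^*\alpha$ is non-negative. As the level tends to $0$, it tends to the arc length of $\partial u$ near each immersed boundary point. Stokes' theorem gives
$$l\ \ge\ \operatorname{length}(\partial u)+\int u^*d\alpha .$$
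A closed hyperbolic geodesic minimizes length in its class, so $u^*d\alpha=0$. Hence $u$ maps into the holomorphic cylinder over the geodesic, and is an isomorphism onto one half of it.

The loops $\partial u_n$ therefore converge in $C^1$ to an immersed parametrization of the geodesic. So $d(\partial u_n)=d_0[\partial u_n]$ for large $n$, a contradiction.
\end{proof}

\subsection{The initial data}

Let $\cC$ be a configuration in an oriented part of $L$, with pairwise transverse curves. A \emph{collar} along $C_i$ is a Lagrangian annulus with one boundary component equal to $C_i$, such that, for an inward vector $\nu$, the covector $\omega(\cdot,\nu)|_{TL}$ is positive on vectors pointing to the left of $C_i$. The basic example is one half of the conormal bundle of $C_i$ in $T^*L$.

\begin{defn}
The configuration $\cC$ \emph{bounds discs} if there are embedded Lagrangian discs $D_i\subset\operatorname{int}W$ with $\partial D_i=C_i$, which are collars near the boundary, and whose interiors are disjoint from $L$ and from each other.
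\end{defn}

Now let $\cC$ be tight in $\Sigma$, and let $\gamma$ be a positive arc in minimal position. Join the ends of $\gamma$ by a band \emph{with a half twist}. We get a surface $\Sigma^+$, in which $\gamma$ closes up to a one-sided simple loop $\hat\gamma$. The twist is what will make the index of $g$ odd. Let $L$ be the double of $\Sigma^+$; it has $\chi(L)<0$ and retracts onto $\Sigma^+$.

\begin{prop}\label{init}
There are $(W,g,\eta)$ satisfying {\rm(H)}, and a cylindrical structure on the end, such that $L$ is an exact Lagrangian in $W$, the configuration $\cC$ bounds discs, and $Z(L)=[\hat\gamma]$.
\end{prop}
\begin{proof}
Write a neighbourhood of $\hat\gamma$ as the M\"obius band $\{|q_2|<4\}/(q_1,q_2)\sim(q_1+1,-q_2)$. Here $\hat\gamma$ is the $q_1$-axis and the curves $C_i$ meet the band in segments $q_1=\text{const}$. Since $\gamma$ is positive, their half conormal bundles lie in $\{p_2=0,\ p_1\le0\}$. Extend the flat metric of the band to $L$.

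Take the disc bundle $\{|p|\le3\}$ and attach thin Weinstein handles along the boundaries of the half conormal bundles. The cores of the handles complete these to discs $D_i$. Put $w=q_2+ip_2$, which is defined up to sign, and
$$h(w)=q_2^2-p_2^2+\epsilon\,\kappa(|w|),$$
where $\kappa\ge0$ equals $1$ near $0$ and is supported in $[0,\frac12)$. Remove the set $\{p_1>h(w)\}$ over the band, and round the corner independently of $\epsilon$. This does not affect $L$ or the discs. For small $\epsilon$ we have $h-p_2\partial_{p_2}h>0$, so the result is a Liouville domain $W$.

Let $Y=\{p_1=h(w),\ |w|<1\}\subset\partial W$. Along Reeb orbits in $Y$, the coordinate $w$ follows the Hamiltonian flow of $h$, whose only critical point is a saddle at $0$. So the only simple closed orbit in $Y$ is $g=\{w=0\}$, of period $\epsilon$. Because of the half twist its return map has negative real eigenvalues, so its index is odd. The Reeb field does not depend on $\epsilon$ near $\partial W\setminus Y$, so the closed orbits that leave $Y$ have periods bounded below independently of $\epsilon$. Let $\eta$ count the passages through the twisted band after retracting to $\Sigma^+$. It vanishes on the $C_i$, so it extends to $W$. Thus (H) holds for small $\epsilon$.

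Let $\mathcal V$ be the union of $W\cap\{|w|<1,\ p_1>-2\}$ and $[0,\infty)\times Y$, and extend $w$ by translation. Choose $J$ independent of $\epsilon$ near the boundary of $\mathcal V$, such that $S=\{w=0\}$ is holomorphic and $q+ip$ are holomorphic coordinates near $S\cap L$. By Stokes' theorem, the part of a half-cylinder below level $r$ of the end has area at most $\epsilon e^r$. If it met the boundary of $\mathcal V$ at level $r$ (or in $W$, with $r=0$), monotonicity would give it area at least $ce^r$ below level $r+1$, with $c$ independent of $\epsilon$. So for small $\epsilon$ all half-cylinders lie in $\mathcal V$.

Suppose one of them, $u$, is not contained in $S$. The function $w^2\circ u$ is real and non-negative on the boundary, and its zeros count positively. So its winding number at infinity is non-negative. On the other hand, $w\circ u$ approaches $0$ along an eigenfunction of the asymptotic operator with negative eigenvalue \cite{HWZ}. On the double cover of $g$, the Conley--Zehnder index in the coordinate $w$ is $0$, so this eigenfunction winds at most $0$ times. It is antiperiodic, so its winding number is odd. Hence $w^2\circ u$ winds at most $-1$ times, a contradiction.

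The only half-cylinder is therefore $S\cap\{p_1\ge0\}$. In the normal frame $e^{i\pi t}$ its Conley--Zehnder and boundary Maslov indices are $-1$ and $1$, so it has index $0$. It is immersed, hence regular. Its boundary is the simple loop $\hat\gamma$, so its sign is positive.
\end{proof}

\section{Mutation via Lagrangian surgery}

\subsection{Moving the discs}

\begin{lemma}\label{collar}
Suppose $\cC$ bounds discs.
\begin{enumerate}
\item The discs can be changed near $L$ so as to agree near their boundaries with any prescribed collars.
\item If the curves are moved by isotopies during which they are tangent only with opposite orientations, the new curves bound discs.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Take cotangent coordinates with $C_i=\{q_2=0\}$. A collar has equations $p_1=\partial_{q_1}\varphi$, $q_2=-\partial_{p_2}\varphi$, for a function $\varphi(q_1,p_2)=O(p_2^2)$ defined for $p_2\ge0$. Interpolate between two such functions with a cutoff $\chi(p_2/r)$. Then $q_2$ and $p_1/p_2$ are $O(p_2)$, uniformly in $r$. So the modified part stays in a thin cone around the half conormal bundle. Away from $L$, these cones are disjoint for different $i$.

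(2) By (1), assume that the collars are half conormal bundles. The isotopy of curves induces a Legendrian isotopy of their link in the cosphere bundle. Extend it to a contact isotopy, lift it to a homogeneous Hamiltonian on $T^*L\setminus L$, and cut this off outside a small neighbourhood of $L$. Its flow carries the old discs to new ones.
\end{proof}

\subsection{The surgery}

On $\C^2$ with coordinates $(a,b)$, put
$$z=ab,\qquad x=\operatorname{Re}z,\qquad\mu=|a|^2-|b|^2,\qquad\theta=\arg a .$$
The standard Liouville form is $\frac12(\mu\,d\theta+|b|^2d\arg z)$. For a path $c$ in the $z$-plane, the surface $\{\mu=0,\ z\in c\}$ is Lagrangian. Let $H_s$ be the one over the line $\R+is$. For $s\neq0$ it is a cylinder with coordinates $(x,\theta)$. For $s=0$ it is the union of the planes $P=\{b=\bar a\}$ and $iP$. The surface over the segment $[0,is]$ is a disc attached to $H_s$ along $x=0$. It is a collar for the choice of left side $\{sx<0\}$.

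Let $\cC$ be tight and bound discs, and put $C=C_k$. By Weinstein's theorem and the normal form for clean intersections \cite{Po}, a neighbourhood of $D_k$ can be identified with a neighbourhood of the disc over $[0,i]$, so that $L$ becomes $H_1$. Exchanging $a$ and $b$ if necessary, $C$ is oriented by $\theta$. Positive crossings of $C$ are then those with $x$ increasing. We work in
$$U=\{z\in V,\ |\mu|<\delta\},$$
where $V$ is a thin neighbourhood of $[0,i]$ and $\delta$ is small.

Push a thin finger of the line $c_1=\R+i$ down inside $V$, across the origin. This gives embedded paths $c_s$, for $-s_0\le s\le1$, which agree with $c_1$ near $\partial V$. We require that only $c_0$ passes through $0$, and that $c_s$ agrees with $\R+is$ in a fixed neighbourhood of $0$ for $|s|\le s_0$. By adding a small bump elsewhere, we arrange that
\begin{equation}\label{area}
\int_{c_s\cap V}|z|\,d\arg z\quad\text{is independent of }s .
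\end{equation}
(The bump depends on $s$ like $s\log|s|$, so the family is smooth after a reparametrization of $s$ that is flat at $0$.)

Let $L_s$ be obtained from $L$ by using $c_s$ in place of $c_1$. By \eqref{area}, $L_s$ is an exact embedded Lagrangian for $s\neq0$, while $L_0$ has one node. We identify each $L_s$, $s\neq0$, with $L$ by means of $\theta$ and the parameter along $c_s$. Put $L'=L_{-s_0}$.

\begin{prop}\label{discs}
If $\mu_k\cC$ is coherent, then a tight representative of it bounds discs on $L'$.
\end{prop}
\begin{proof}
\emph{Step 1: strips.} Symplectic parallel transport for the function $z$ preserves $\mu$ and commutes with the rotations $(a,b)\mapsto(e^{i\phi}a,e^{-i\phi}b)$. Transporting a segment $\{\theta=\text{const},\ 0\le\pm\mu<\delta\}$ of a fibre along $c_1$ sweeps out a Lagrangian strip $S_1$. By Lemma \ref{collar}, applied before choosing $U$, we may assume that the discs $D_i$, $i\neq k$, meet $U$ exactly in such strips, one for each crossing with $C$. Since $\omega(\partial_\theta,\cdot)=-\frac12d\mu$, the strips of the negative crossings lie in $\mu\ge0$, and those of the positive crossings in $\mu\le0$.

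For $\mu\neq0$, transport is defined along every $c_s$. Transport the same segment along $c_s$ from the left end. At the right end it differs from the old one by a rotation through an angle $\phi_s(\mu)$, chosen continuously with $\phi_1=0$. This angle is bounded, because $d\theta=\frac{|b|^2}{|a|^2+|b|^2}\,d\arg z$ along horizontal paths.

We undo the rotation over a fixed segment of $c_1$ near the right end, using the flow of $\chi(x)G_s(\mu)$. Here $\chi$ increases strictly from $0$ to $1$ on that segment, $G_s'$ is the appropriate multiple of $\phi_s$, and $G_s(0)=0$. This flow moves $z$ only by $O(\delta)$. We obtain Lagrangian strips $S_s$ in $\{0<\pm\mu<\delta\}$, which agree with $S_1$ near both ends. As $c_{-s_0}$ avoids the origin, $S_{-s_0}$ extends smoothly to $\mu=0$, where it is part of a collar on $L'$.

\emph{Step 2: discs.} The isotopy $S_s$ is generated by functions on $S_s$ that vanish near the left end and are constant near the right end. The constant is the derivative in $s$ of the integral of the Liouville form along any level of $\mu$ in $S_s$. Letting $\mu\to0$ in these integrals and using \eqref{area}, we see that it is zero.

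The strips on one side of $\mu=0$ are rotations of each other, and $(z,\mu)$ embeds each of them. So the generating functions extend to a single function of $(z,\mu)$ on $U\setminus\{\mu=0\}$, vanishing for $z$ near $\partial V$. Multiply it by a cutoff in $\mu$ that is $1$ near $0$ and vanishes near $\pm\delta$. Its flow preserves $\mu$, is the identity near $\partial U$, and takes $S_1$ to $S_{-s_0}$ near $\mu=0$.

This flow takes the $D_i$, $i\neq k$, to discs attached to $L'$, whose interiors are disjoint and avoid $U\cap\{\mu=0\}$. For $D_k'$ take the disc over $[0,-is_0]$, which lies in $\mu=0$. Its boundary is $C$ reversed.

\emph{Step 3: the new curves.} Where $\mu>0$ the coordinate $a$ does not vanish, so the variation of $\theta$ along a strip is unchanged. Where $\mu<0$ the variation of $\arg b$ is unchanged, and that of $\arg z$ increases by $2\pi$; so that of $\theta$ increases by $2\pi$. Thus the loop $C$ is inserted exactly at the positive crossings, and the new curves represent $\mu_k\cC$. The old crossings outside $U$ persist. The new crossings are one for each pair of a positive and a negative strand in $U$.

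\emph{Step 4: tightening.} A system of curves can be put in minimal position by Reidemeister moves that never increase the number of crossings \cite{dGS}. Our curves are simple, so these are triple point moves and removals of bigons. By Lemma \ref{collar}(2), it suffices to show that the two sides of each bigon run in opposite directions.

For two given curves, the old crossings all have one sign, and so do the new ones. The corners of a bigon have opposite signs, so one is old and one is new. Lift the two curves to the universal cover, in their position before tightening. The new corner lies in a lift of the annulus around $C$. The two lifted curves cross this annulus once each, in opposite directions, and the old corner lies on one side of it. So they meet the two corners in opposite orders. The moves do not change the order of the remaining crossings of two given lifts, and the claim follows.
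\end{proof}

\subsection{The exchange relation}

Choose a hyperbolic metric on $L$ in which $C$ is a geodesic. For a loop $\beta$ transverse to $C$ and $\sigma=\pm1$, put
$$R^\pm_\sigma(\beta)=\sum_I\sigma^{|I|}\,[\beta_I],$$
where $I$ runs over all sets of positive crossings for $R^+$, and of negative crossings for $R^-$.

\begin{thm}\label{wall}
There are finitely many loops $\beta$ and integers $m_\beta$ such that
$$Z(L)=\sum_\beta m_\beta\,R_1^-(\beta),\qquad Z(L')=\sum_\beta m_\beta\,R_1^+(\beta).$$
\end{thm}
\begin{proof}
By Proposition \ref{inv} we may compute on $L_s$ for small $s>0$ and small $s<0$. Take $J$ standard in a small ball around the node.

\emph{Step 1: polygons.} A \emph{polygon} is a half-cylinder with boundary on $L_0$, required only to be continuous at the boundary points sent to the node. We call these points \emph{corners}. Near a corner, with local coordinate $\xi$ in an upper half-disc, the function $\zeta=ab$ is real on the boundary and extends by reflection. It is not identically zero, so there are finitely many corners. Let $m\ge1$ be its order at the corner.

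Either $(a,b)$ or $\xi^{-1/2}(a,b)$ has its boundary values in just one of the planes $P$, $iP$, and so extends by reflection. It follows that
\begin{equation}\label{unfold}
a=\zeta^{1/2}e^{ih},\qquad b=\zeta^{1/2}e^{-ih},\qquad\zeta=\pm v^m,
\end{equation}
where $v,h$ are holomorphic and real on the boundary, and $v$ has a simple zero at the corner.

Use $(v,h)$ as the unknowns on a small half-disc $\Delta$ around each corner. Near the semicircle of $\Delta$, formula \eqref{unfold} is a holomorphic change of coordinates taking $\R^2$ to $L_0$. In this way, the nearby polygons with the same orders become the holomorphic sections of a fibre bundle over $\A$, with a \emph{smooth} totally real boundary condition. We call this the unfolded problem.

The form $da\wedge db$ is imaginary on every $H_s$, including $H_0$. The Maslov index depends only on the phase of this form, so the usual index formula defines $\operatorname{ind}(u)$ for a polygon. In the coordinates \eqref{unfold} we have $da\wedge db=i\,dh\wedge d\zeta$, which vanishes to order $m-1$. So the unfolded problem has index
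$$\operatorname{ind}(u)-\sum_{\text{corners}}(m-1).$$
As in Lemma \ref{basic}(2), choose $J$ regular for all unfolded problems. Then a polygon of index $0$ has $m=1$ at each corner, and its linearized operator is invertible. By the vector field argument of Lemma \ref{basic}(3), it is immersed away from the corners.

\emph{Step 2: compactness.} Let $s_n\to0$, and let $u_n$ be half-cylinders of index $0$ on $L_{s_n}$, or polygons if $s_n=0$. We show that they are equicontinuous at the boundary. Their energies are bounded. By the length--area argument, each boundary point is therefore surrounded by a semicircle with arbitrarily short image, whose radius is bounded below independently of $n$.

Points of $L_s$ that are close in $W$ are joined by a short path in $L_s$, uniformly in $s$. So the primitive of $\lambda$ on $L_{s_n}$ takes close values at the two ends of the semicircle. By Stokes' theorem, the enclosed half-disc has small area. If its image had diameter at least $r$, it would contain a point at distance at least $r/5$ from both the node and the image of the semicircle. Monotonicity holds uniformly near such points, and would bound the area from below. This proves equicontinuity.

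In the interior and at the puncture, the argument of Lemma \ref{basic}(1) applies. So a subsequence converges to a polygon of index $0$, uniformly near the corners and smoothly elsewhere.

\emph{Step 3: gluing.} Fix a polygon of index $0$. At a corner, let $e=\pm1$ be the sign of $d\zeta/d\xi$, which is the sign of the crossing with $C$. On a small $\Delta$ the function $\zeta$ is univalent, with $e\operatorname{Im}\zeta\ge0$. Put $f=(\zeta+ie|s|)^{1/2}$, which has no zero for $s\neq0$, and consider the two substitutions
\begin{equation}\label{charts}
\text{(A)}\quad a=fe^{ih},\ \ b=\frac{\zeta+is}{a};\qquad\qquad
\text{(B)}\quad b=fe^{-ih},\ \ a=\frac{\zeta+is}{b}.
\end{equation}
For $s\neq0$, both are local biholomorphisms taking real $(\zeta,h)$ to $H_s$. Near the semicircle, both converge to \eqref{unfold} as $s\to0$. They coincide if $es>0$. If $es<0$, then $\zeta+is$ has one zero in $\Delta$, which is a zero of $b$ in (A) and of $a$ in (B).

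Choose (A) or (B) at each corner with $es<0$. This gives a small deformation of the unfolded problem. By the implicit function theorem it has a unique solution near the polygon, and this solution is a regular half-cylinder on $L_s$.

Conversely, let $u_n$ converge to the polygon as in Step 2. On $\Delta$ the functions $\zeta_n=ab-is_n$ are real on the boundary, and converge smoothly to $\zeta$ by reflection. So $ab$ has no zero in $\Delta$ if $es_n>0$, and one simple zero if $es_n<0$. One of $a,b$ therefore has no zero, and we use it in \eqref{charts} to define $h_n$. (If $s_n=0$ we use \eqref{unfold}.) This function is real on the boundary and converges on the semicircle, so it converges on $\Delta$. Hence $u_n$ is one of the solutions just constructed, for large $n$.

Taking $s_n=0$ shows that there are finitely many polygons of index $0$. Taking $s_n\neq0$ shows that we have found all of $\mathcal M(L_s,J)$ for small $s$.

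\emph{Step 4: signs.} On each $\Delta$, the boundary of a glued curve is a graph over $x=\zeta$. With the choice (A), the angle $\theta=\arg f+h$ is the same for $s$ and $-s$, up to a small error. Changing (A) to (B) multiplies $a$ by $(\zeta+is)/(\zeta-is)$, which adds one turn in the direction of $C$.

Let $\beta$ be the boundary obtained by choosing (A) everywhere. The boundaries of the glued curves are then regularly homotopic to the $\beta_I$, where $I$ runs over the sets of negative crossings if $s>0$, and of positive crossings if $s<0$. Let $\widetilde Z$ be defined as in \eqref{Z} but without the term $d_0$. By Lemma \ref{parity}, the pair $(\widetilde Z(L),\widetilde Z(L'))$ is an integer combination of pairs
$$R(\beta)=\big(R^-_\sigma(\beta),\,R^+_\sigma(\beta)\big),\qquad\sigma=(-1)^{\beta\cdot C-1}.$$

Suppose a lift of $\beta$ crosses some lift of $C$ twice. Then it does so at two consecutive crossings, one of each sign. Inserting $C$ at either of them gives the same class. So $R(\beta)=R(\beta')+\sigma R(\beta'')$, where $\beta'$ is $\beta$ with these two crossings removed, and $\beta''$ has a parallel copy of $C$ in their place. Repeating this, we may assume that a lift of $\beta$ crosses each lift of $C$ at most once. We may then replace $\beta$ by its geodesic without changing $R(\beta)$.

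All the classes involved have $\eta=1$, so they are primitive. For a geodesic, Lemma \ref{parity} gives $(-1)^{d_0[\beta_I]}=(-1)^{d(\beta)}\sigma^{|I|}$. Restoring the term $d_0$ thus turns $R^\pm_\sigma(\beta)$ into $(-1)^{d(\beta)}R^\pm_1(\beta)$, and the theorem follows.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Apply Proposition \ref{init} to $\cC_0$ and $\gamma$. By Proposition \ref{discs} and admissibility, the $m$ surgeries can be performed in turn. They give exact Lagrangians $L^{(0)},\dots,L^{(m)}$ in $W$, all identified with $L$.

Extend a generic $\rho_m$ to $\Sigma^+$ by giving the band an arbitrary holonomy $T\in GL_N(\C)$, and pull it back to $L$ by the retraction. Define $\rho_{m-1},\dots,\rho_0$ on $L$ by regluing along the mutated curves, as in \eqref{mut}.

At the $j$-th step, let $Y$ stand for the monodromy around the mutated curve. The sum $R_1^-(\beta)$ inserts a factor $1+Y$ at each negative crossing. This cancels the factor $(1+Y)^{-1}$ from \eqref{mut}, and leaves a factor $1+Y$ at each positive crossing. So $\tr\rho_{j-1}(R_1^-(\beta))=\tr\rho_j(R_1^+(\beta))$. By Theorem \ref{wall}, $\tr\rho_j(Z(L^{(j)}))$ does not depend on $j$. Comparing $j=0$ and $j=m$, and using Theorem \ref{pos}, we get a finite sum
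\begin{equation}\label{trace}
\tr\big(\rho_0(\gamma)\,T\big)=\sum_{\beta}n_{\beta}\,\tr\rho_m(\beta),\qquad n_\beta\in\Z_{>0}.
\end{equation}
Here $\beta$ runs over cyclically reduced closed paths in the graph made of $\Gamma$ and the edge of the band. The sum does not depend on $N$.

The right side of \eqref{trace} is linear in $T$ for generic $\rho_m$, hence for all $\rho_m$. Suppose some $\beta$ passes through the band backwards. Complete the immersed circle $\beta$ to a finite cover of the graph in which it lifts to an embedded circle. Let the edges act by the permutation matrices of this cover, and replace the non-zero entries of $T$ by independent variables. The right side becomes a sum of Laurent monomials with positive coefficients, and one of them has a negative exponent. This contradicts linearity.

So no $\beta$ contains $T^{-1}$, and by homogeneity each contains $T$ exactly once. Each $\beta$ is thus the closure of a path in $\Sigma$ with the same ends as $\gamma$. As \eqref{trace} holds for all $T$, we may remove the trace and the factor $T$. \qed

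\section{Acyclic quivers}

We prove Theorem \ref{acyc} by comparing mutations of curves with braiding of exceptional sequences.

\begin{proof}[Proof of Theorem \ref{acyc}]
Put $\cC_0$ in tight position. All mutated curves lie in a regular neighbourhood of $\bigcup C_i$, so we may assume that $\Sigma$ is a plumbing. The classes $[C_i]$ are then independent, so the $C_i$ are exact for a suitable Liouville form on $\Sigma$.

As the quiver is acyclic, we can number the curves so that, for $i<j$, all generators of the Floer complex $CF^*(C_i,C_j)$ are odd. Choose a line field and gradings near the crossings so that they all have degree $1$, and extend these along the edges of the graph. In the directed Fukaya category of $(C_1,\dots,C_n)$, all products of non-identity morphisms vanish for degree reasons. Its derived category is therefore $D^b(\mathcal S)$, where $\mathcal S$ is the category of representations of an acyclic quiver, and the $C_i$ correspond to the simple objects $S_i$. We use two known results.

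\smallskip
(a) (Seidel \cite[Chapter III]{Se}.) Apply a sequence of Hurwitz moves to $(C_1,\dots,C_n)$, and the same braid moves to the exceptional sequence $(S_1,\dots,S_n)$. The resulting graded curves $V_i$ and objects $X_i$ satisfy $HF^*(V_i,V_j)=\operatorname{Ext}^*(X_i,X_j)$ for $i<j$. The map $[S_i]\mapsto[C_i]$ takes $[X_i]$ to $[V_i]$.

\smallskip
(b) (Speyer and Thomas \cite[Section 4, last lemma and its proof]{ST}.) Call an exceptional sequence of length $n$ noncrossing if its terms lie in $\mathcal S\cup\mathcal S[-1]$ and there is no $\operatorname{Hom}$ or $\operatorname{Ext}^{-1}$ between distinct terms. Let $X_k\in\mathcal S$ be a term of such a sequence. After exchanging orthogonal neighbours, one can braid $X_k$ over exactly those $X_j$ with $\operatorname{Ext}^1(X_k,X_j)\neq0$ and shift it by $[-1]$, and the result is noncrossing. If $X_k\in\mathcal S[-1]$, the same holds with $\operatorname{Ext}^1(X_j,X_k)$ and $[1]$.

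\smallskip
For an exceptional pair in a hereditary category, $\operatorname{Ext}^*$ is concentrated in one degree \cite[Section 4.1]{ST}. For non-isotopic curves, the dimension of $HF^*$ is the geometric intersection number, and its Euler characteristic is the algebraic one, up to sign. So by (a), every configuration obtained by Hurwitz moves is coherent, and orthogonal objects correspond to disjoint curves.

The sequence of simple objects is noncrossing. In a noncrossing sequence with $X_k\in\mathcal S$, the only groups between $X_k$ and another term that can be non-zero are
$$\operatorname{Ext}^1(X_k,X_j),\qquad\operatorname{Ext}^2(X_k,X_j),\qquad\operatorname{Ext}^1(X_j,X_k).$$
The first gives $V_j\cdot V_k$ one sign, and the other two give it the opposite sign. The case $X_k\in\mathcal S[-1]$ is symmetric. So the move in (b) reverses $V_k$, and twists exactly the curves for which $V_j\cdot V_k$ has one given sign, adding $|V_j\cdot V_k|\,[V_k]$ to their classes.

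If that sign is positive, this is $\mu_k$. If it is negative, it differs from $\mu_k$ by a Dehn twist of the whole configuration. By induction, every iterated mutation of $\cC_0$ is diffeomorphic to a configuration obtained by Hurwitz moves, up to orientations. It is therefore coherent.
\end{proof}

\section{Conclusion and open questions}

We have shown that the NC positive Laurent property holds along every admissible sequence of mutations, in any rank, and that admissibility is automatic for acyclic quivers. The Laurent property comes from the compactness of a moduli space. Positivity comes from the fact that a hyperbolic geodesic has no kinks.

Two restrictions remain. Theorem \ref{main} needs an admissible sequence, and we do not claim that every quiver has a configuration for which all sequences are admissible. Moreover, it concerns holonomies of arcs, and we do not claim that every curve of every seed has a dual arc. When there is none, we expect the NC variable to be a quasideterminant of higher order, and it is not clear what positivity should mean for it.

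Finally, our formula for the coefficients is geometric. It would be interesting to enumerate the half-cylinders by a combinatorial model, extending the dimers of \cite{DF} and the lattice paths of \cite{LS1}.

\end{document}
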